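\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{cons}[defi]{Construction}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}
\newcommand{\F}{\mathfrak F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\pt}{\mathbf o}
\newcommand{\sq}{\rightsquigarrow}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lo}{\otimes^{\mathbf L}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}

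\title{Non-additivity of Deviations in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be an artinian local ring containing $\mathbb Q$. For every $N$ we construct a flat local homomorphism $R\to S$ of noetherian rings that kills the indecomposables of $\Tor^R_j(k,k)$ for all odd $j$ between $3$ and $N$. Unless $R$ is a complete intersection, the third and fourth deviations of $S$ are then smaller than the sums of those of the base and the fibre. This disproves Andr\'e's additivity conjecture in characteristic zero. The proof maps a differential graded algebra on finitely many odd variables to a Koszul complex over an ordinary flat algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Deviations in flat families}
Let $(R,\m,k)$ be a noetherian local ring, and let $\pi_*(R)$ be the indecomposables of the divided power algebra $\Tor^R_*(k,k)$. The \emph{deviations} $\varepsilon_j(R)=\dim_k\pi_j(R)$ carry the same information as the Poincar\'e series of $R$. The first is the embedding dimension, the second counts defining equations, and the third vanishes exactly when $R$ is a complete intersection, see \cite[\S7]{Avr98}.

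Let $R\to S$ be a flat local homomorphism with fibre $\overline S=S/\m S$, and suppose for simplicity that the residue fields agree. Avramov \cite{Avr77} constructed exact sequences
\[
0\to\pi_{2i}(R)\to\pi_{2i}(S)\to\pi_{2i}(\overline S)\to
\pi_{2i-1}(R)\to\pi_{2i-1}(S)\to\pi_{2i-1}(\overline S)\to0 .
\]
If $\delta_i$ denotes the rank of the middle map, then
\begin{equation}\label{eq:add}
\varepsilon_j(S)=\varepsilon_j(R)+\varepsilon_j(\overline S)-\delta_i
\qquad\text{for } j=2i-1,\ 2i.
\end{equation}
The integer $\delta_1$ is nonzero already for $k[[t^2]]\subset k[[t]]$. On the other hand, only finitely many $\delta_i$ are nonzero, and Andr\'e conjectured that $\delta_i=0$ for all $i\geq2$, so that deviations are additive from the third one on. This is known in residue characteristic two. We refer to \cite{And82} and \cite[\S7.4]{Avr98} for these results, and to \cite{SW26} for a recent account of the exact sequences.

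\subsection*{The obstacle of flatness}
The conjecture is easily violated by differential graded (dg) algebras. Take $R=k[a,b]/(a,b)^2$ and
\[
A=R\langle e_1,e_2,\zeta\mid de_1=a,\ de_2=b,\ d\zeta=ae_1e_2\rangle .
\]
The variable $\zeta$ has degree three and kills a class in $\pi_3(R)$. As all variables are odd, $A$ is a finite complex of free $R$-modules. Its fibre, however, has homology up to degree five. To obtain a flat ring we must remove this homology, while keeping both the noetherian property and the relation imposed by $\zeta$.

A similar passage from complexes to modules underlies the construction of modules of finite length and finite projective dimension by Roberts and Srinivas \cite{RS03}, which rests on the localization theorem of \cite{TT90}. More recently, Ma \cite{Ma26} realized certain complexes with two homology modules as reductions of modules modulo a new variable. We also trade homological degrees for new variables. We have to do so repeatedly, and at the end we have to recover a multiplication.

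\subsection*{Results}
Our main result says that, over an artinian base of characteristic zero, any finite number of the integers $\delta_2,\delta_3,\dots$ can be as large as the exact sequences allow.

\begin{thm}[Theorem \ref{thm:main}]\label{intro:1}
Let $R$ be an artinian local ring containing $\mathbb Q$, and let $N$ be an integer. There is a flat local homomorphism $R\to S$ to a complete noetherian local ring with the same residue field, such that $\pi_j(R)\to\pi_j(S)$ is zero for every odd $j$ with $3\le j\le N$.
\end{thm}

Thus Andr\'e's conjecture fails over \emph{every} artinian local $\mathbb Q$-algebra that is not a complete intersection (Corollary \ref{cor:andre}). For $R=\mathbb Q[a,b]/(a,b)^2$ we obtain $\varepsilon_3(S)=\varepsilon_3(\overline S)$, where the conjecture predicts $\varepsilon_3(\overline S)+2$. To our knowledge, no flat homomorphism with $\delta_i\neq0$ for some $i\ge2$ was known in characteristic zero. We deduce Theorem \ref{intro:1} from the following statement about dg algebras.

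\begin{thm}[Theorem \ref{thm:algebra}]\label{intro:2}
Let $R$ be a connected graded artinian Gorenstein algebra over a field of characteristic zero. Let $A$ be a dg algebra with $H_0(A)\ne0$, obtained from $R$ by adjoining finitely many exterior variables of odd degree. For some $n$ there exist a module-finite local $R[[t_1,\dots,t_n]]$-algebra $S$, flat over $R$, and a map of dg $R$-algebras from $A$ to the Koszul complex $\Kos(t_1,\dots,t_n;S)$.
\end{thm}

\subsubsection*{On the characteristic zero condition}
We use that the free graded-commutative algebra on an acyclic complex has trivial homology, and that $\pi_*$ is computed by the cotangent complex. Both fail in positive characteristic, about which we make no claim.

\subsubsection*{On the size of the examples}
The ring $S$ has positive dimension, and the proof gives no useful bound on its number of generators. We do not know whether $S$ can be chosen artinian.

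\subsection*{Outline}
Section \ref{sec:universal} introduces a dg algebra $B_n$ that classifies maps from $A$ to Koszul complexes. In Section \ref{sec:modules} we construct $B_n$-modules that are flat over $R$. In Section \ref{sec:algebras} we use them to build a flat $B_n$-algebra, which proves Theorem \ref{intro:2}. Theorem \ref{intro:1} is proved in Section \ref{sec:deviations}.

\subsection*{Notation}
\begin{enumerate}
\item The letter $k$ denotes a field of characteristic zero, and unadorned tensor products are over $k$. We write $O_n=k[[t_1,\dots,t_n]]$.
\item Complexes are graded homologically, and dg algebras are graded-commutative and non-negatively graded. A complex \emph{lies in} $[a,b]$ if its homology vanishes outside these degrees. It is \emph{discrete} if it lies in $[0,0]$, and we then identify it with its homology.
\item Maps of dg modules are taken in the derived category unless they are called chain maps. An \emph{extension} of $V$ by $U$ is the middle term of an exact triangle $U\to E\to V$. We write $X/f$ for the cone of multiplication by $f$ on $X$.
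\end{enumerate}

\section{The universal algebra}\label{sec:universal}

Until the end of Section \ref{sec:algebras}, we fix a non-negatively graded artinian Gorenstein $k$-algebra $R$, with $R_0=k$ and maximal ideal $\m$. This grading is not homological, and it is used only in Lemma \ref{lem:K1}. We also fix a dg $R$-algebra $A$ with $H_0(A)\neq0$, which is free on a finite ordered set of variables $g$ of odd degree, each $d_Ag$ being a polynomial in the earlier variables. The ideal $\m_A$ generated by $\m$ and the variables contains $d_A(A)$ and is nilpotent. Fix $c$ with $\m_A^c=0$.

The next definition is a truncated form of Haefliger's model for a space of sections \cite{Hae82}. We write $\xi_I$, for $I\subseteq\{1,\dots,n\}$, for the usual basis of the Koszul complex on $t=(t_1,\dots,t_n)$.

\begin{defi}
Let $B_n$ be the free graded-commutative $R\otimes O_n$-algebra on variables $g_I$ of degree $|g|-|I|$, where $g$ is a variable of $A$ and $|I|\le|g|$. Its differential is the unique $R\otimes O_n$-linear derivation for which the $R$-algebra map
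\begin{equation}\label{eq:univ}
A\longrightarrow\Kos(t;B_n),\qquad g\longmapsto\sum_Ig_I\xi_I,
\end{equation}
commutes with differentials. Comparing the coefficients of $\xi_I$ determines $dg_I$ and shows that $d^2=0$. Let $F$ be the ideal generated by the $g_I$ with $I\ne\emptyset$. It is the kernel of the dg algebra map $B_n\to A\otimes O_n$ sending $g_\emptyset$ to $g$ and the other variables to zero.
\end{defi}

For a dg $R\otimes O_n$-algebra $S$, maps $B_n\to S$ correspond to dg $R$-algebra maps $A\to\Kos(t;S)$. This gives the following functoriality. Let $\psi\colon O_l\to O_n$ be a flat local $k$-algebra map, and choose expressions $\psi(t_i)=\sum_jc_{ij}t_j$. The rule $\xi_i\mapsto\sum_j c_{ij}\xi_j$ induces a map
\begin{equation}\label{eq:pull}
B_n\longrightarrow B_l\otimes_{O_l}O_n,\qquad g_J\longmapsto\sum_{|I|=|J|}\det(c_{I,J})\,g_I,
\end{equation}
which respects the ideals $F$. Hence a dg $B_l$-module $X$ gives a dg $B_n$-module $\psi^*X=X\otimes_{O_l}O_n$.

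For $1\le i\le n$, put
\[
Y_i=\{g_I: i\notin I,\ |I|=|g|\},\qquad P_i=R\otimes O_n[1/t_i][Y_i].
\]

\begin{lem}\label{lem:chart}
The algebra $B_n[1/t_i]$ is free over $P_i$ on the elements $g_I$ and $dg_I$ with $i\notin I$ and $|I|<|g|$. The inclusion $P_i\to B_n[1/t_i]$ is a quasi-isomorphism. The ideal of $P_i=H_0(B_n)[1/t_i]$ defined by $F$ contains $Y_i$ and is contained in $(\m,Y_i)$.
\end{lem}

\begin{proof}
For such $I$, the element $dg_I$ is the sum of $\pm t_ig_{I\cup\{i\}}$, a linear combination of variables $g_J$ with $i\notin J$, and a polynomial in variables attached to earlier generators of $A$. So the change of generators is triangular. The second claim follows since $k$ has characteristic zero. Finally, the composite $B_n[1/t_i]\to A\otimes O_n[1/t_i]\to O_n[1/t_i]$ kills $F$, and its restriction to $P_i$ has kernel $(\m,Y_i)$.
\end{proof}

\begin{defi}
A dg $B_n$-module is \emph{admissible} if it has finite flat dimension over $R$, and its total homology is finitely generated over $O_n$ and killed by a power of $F$. Here and below, an ideal of $B_n$ acts on homology through its part of degree zero.
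\end{defi}

Admissible modules form a triangulated category, and the functors $\psi^*$ preserve them. We record three elementary facts.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} Maps between admissible modules commute with localization at multiplicative subsets of $O_n$. Indeed, the source has a semifree resolution with finitely many generators in each degree, and the target has bounded homology. So a map between localizations lifts after multiplication by an inverted element, which does not change its cone.
\item\label{A2} A discrete admissible module is flat over $R$, because $R$ is artinian.
\item\label{A3} If $X$ has homology of finite length and $X/t_i$ lies in $[0,s+1]$, then $X$ lies in $[0,s]$. Indeed, $t_i$ is neither injective nor surjective on a nonzero module of finite length.
\end{enumerate}

\begin{lem}\label{lem:summand}
Let $\mathcal C$ be a class of complexes of $R$-modules that contains $A$ and is closed under quasi-isomorphisms, extensions and the shift $[1]$. Then $\mathcal C$ contains $R\oplus E$ for some complex $E$.
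\end{lem}

\begin{proof}
The complex $I=(A/R)[-1]$ is finite, free and non-negatively graded, and $A$ is the cone of a chain map $\iota\colon I\to R$ with image in $\m$. The cone of $\iota^{\otimes(j+1)}$ is an extension of the cone of $\iota^{\otimes j}$ by $A\otimes_RI^{\otimes j}\in\mathcal C$, where the powers are taken over $R$. So all these cones belong to $\mathcal C$, and $\iota^{\otimes c}=0$.
\end{proof}

We will combine this with the familiar observation that the cone of the endomorphism $0\oplus\id$ of $U\oplus V$ is $U\oplus U[1]$.

\section{Constructing flat modules}\label{sec:modules}

Given integers $n>r\geq1$, we write
\[
x=(t_1,\dots,t_{r-1},\ t_rt_{r+1}\cdots t_n),\qquad \F=F+(x)\subset B_n .
\]
Thus $x$ is a regular sequence of length $r$ in $O_n$. The goal of this section is the following result.

\begin{thm}\label{thm:modules}
There are integers $r,a_0\ge1$ with the following property. For all $n>r$ and $r\le i\le n$, there is a discrete admissible $B_n$-module $G_i$ that is killed by $\F^{a_0}$, is Cohen--Macaulay of codimension $r$ over $O_n$, and satisfies $G_i[1/t_i]\cong P_i/(Y_i,x)$.
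\end{thm}

We start from a complex built out of $A$, and remove one homological degree at a time at the cost of one more variable. By \ref{A3}, a degree disappears whenever a complex of finite length is deformed so that its generic fibre is zero. We first study when this is possible.

\subsection{Cancelling complexes}
Let $L$ be a field containing $k$. Put $R_L=R\otimes L$, and let $Q$ be the localization of $R_L[z_1,\dots,z_m]$ at $(\m,z)$. Let $\D$ be the category of perfect $Q$-complexes with homology of finite length. Since $Q/\m Q$ is regular, perfect here just means of finite flat dimension over $R$.

In this subsection, a \emph{flat module} is a $Q$-module of finite length that is free over $R_L$. A \emph{point} is a flat module of rank one, that is, a module $Q/(z-a)$ with all $a_l\in\m R_L$. We write $\pt=Q/(z)$. For a flat module $C$ put
\[
\Pi_j(C)=C[j]\oplus C[j+1].
\]
Let $\sq$ be the smallest transitive relation on isomorphism classes in $\D$ such that $U\oplus V\sq E$ whenever $E$ is an extension of $V$ by $U$. It is compatible with direct sums and with extension of the field $L$. For an endomorphism $\theta$ of $C$ we have $\Pi_j(C)\sq\cone(\theta)[j]$. In particular $\Pi_j(C)\sq0$.

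\begin{lem}\label{lem:pairs}
Let $Z=Q/(z-a)$ be a point, and let $C$ be a flat module of rank $\rho$ killed by all $(z_l-a_l)^q$. Then $\Pi_j(Z)^{\oplus\rho q^m}\sq\Pi_j(C)$. In particular, $\Pi_j(Z)^{\oplus c^m}\sq\Pi_j(\pt)$ for every point $Z$.
\end{lem}

\begin{proof}
For $0\le l\le m$ let
\[
C_l=C\otimes_{R_L}R_L[z_{l+1},\dots,z_m]/\big((z_{l+1}-a_{l+1})^q,\dots,(z_m-a_m)^q\big),
\]
where $z_1,\dots,z_l$ act on the first factor and the other variables on the second. Then $C_m=C$, and $C_0$ is an iterated extension of $\rho q^m$ copies of $Z$. So it suffices to show that $\Pi_j(C_{l-1})\sq\Pi_j(C_l)$.

Let $w$ denote the action of $z_l$ on the factor $C$. Consider $C_l[z_l]$, on which $z_l$ now acts as a polynomial variable. The endomorphisms $z_l-w$ and $(z_l-a_l)^q$ commute and are injective, with cokernels $C_l$ and $C_{l-1}$. Hence the cone of $z_l-w$ on $C_{l-1}$ is the cone of $(z_l-a_l)^q=0$ on $C_l$, which is $\Pi_0(C_l)$.
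\end{proof}

Over a Cohen--Macaulay local ring, the Grothendieck group of modules of finite length and finite projective dimension maps isomorphically to that of perfect complexes with homology of finite length, see \cite{RS03} or \cite{FH09}. So $K_0(\D)$ is the Grothendieck group of flat modules.

\begin{lem}\label{lem:cancel}
Let $s\ge1$ and put $\Pi(C)=\bigoplus_{0\le j<s}\Pi_j(C)$. If $X\in\D$ lies in $[0,s]$ and has class zero in $K_0(\D)$, then $X\oplus\Pi(\pt)^{\oplus b}\sq0$ for all large $b$.
\end{lem}

\begin{proof}
Write $X\succ X'$ if $X\oplus\Pi(\pt)^{\oplus b}\sq X'$ for some $b$, and hence for all larger $b$. This relation is transitive and compatible with sums. By Lemma \ref{lem:pairs}, we have $0\succ\Pi_j(C)\succ0$ for all flat $C$ and $0\le j<s$.

Suppose that $X$ lies in $[0,j]$ with $1\le j\le s$. As $R_L$ is Gorenstein, the injective hull of the residue field of $Q$ is a union of flat modules $Q/(z_1^q,\dots,z_m^q)$. Since $X$ is perfect, there are a flat module $C$ and a map $X\to C[j]$ that is injective on $H_j$. Its fibre $X'$ lies in $[0,j-1]$ and is an extension of $X$ by $C[j-1]$. Therefore
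\[
X\succ X\oplus\Pi_{j-1}(C)\succ X'\oplus C[j].
\]
For $2\le j\le s$ we also have $C[j]\succ C[j]\oplus\Pi_{j-2}(C)\succ C[j-2]$. It follows that $X\succ C\oplus C'[1]$ for flat modules $C$ and $C'$, which must have the same class.

For an exact sequence $0\to U\to E\to V\to0$ of flat modules, we have both $U\oplus V\succ E$ and $E\succ E\oplus\Pi_0(U)\succ U\oplus V$. By the definition of the Grothendieck group, there is therefore a flat module $C''$ with $C\oplus C''\succ C'\oplus C''$. We conclude that
\[
C\oplus C'[1]\succ C\oplus C'[1]\oplus\Pi_0(C'')\succ\Pi_0(C'\oplus C'')\succ0.\qedhere
\]
\end{proof}

The last two proofs also show that $\pt$ generates $\D$ as a thick subcategory. The next lemma combines the Swan--Weibel homotopy for graded rings with the proof of Bass's fundamental theorem.

\begin{lem}\label{lem:K1}
The group $K_1(\D)$ is generated by the classes of automorphisms of flat modules.
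\end{lem}

\begin{proof}
Let $T=\Spec R_L[z]$, with origin $o$. For an $L$-scheme $Y$, write $K_*\langle Y\rangle$ for the $K$-theory of $T\times_LY$ with supports in $o\times Y$. Consider the ring map $R\to R[w]$ that multiplies an element of degree $e$ by $w^e$. It sends a class $\kappa\in K_1(\D)$ to a class $\kappa(w)\in K_1\langle\mathbb A^1\rangle$ with $\kappa(1)=\kappa$. The class $\kappa(0)$ is induced from $K_1(\mathbb A^m_L\text{ on }o)=L^\times$, so it is represented by a scalar automorphism of $\pt$.

By \cite[7.3, 7.4]{TT90} there is an exact sequence
\[
K_1\langle\mathbb P^1\rangle\to K_1\langle\mathbb A^1\rangle\xrightarrow{\ \partial\ }K_0(T\times\mathbb P^1\text{ on }o\times\infty)\to K_0\langle\mathbb P^1\rangle,
\]
in which the image of the first map consists of classes pulled back from $T$. We can write $\partial\kappa(w)=[C,\nu]-[C',\nu']$, where $C,C'$ are flat modules and the nilpotent endomorphisms $\nu,\nu'$ give the action of $1/w$. Pushing forward to $T$ shows that $[C]=[C']$. The automorphism $1-w\nu$ of $C[w]$ has boundary $[C,\nu]-[C,0]$. Hence $\kappa(w)-[1-w\nu]+[1-w\nu']$ is pulled back from $T$. Evaluating at $0$ and $1$ gives $\kappa=\kappa(0)+[1-\nu]-[1-\nu']$.
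\end{proof}

\subsection{Perturbing families}
Fix $r\geq1$ and write $t=t_r$. Let $\Sigma$ be a finite subset of $(tk[[t]])^{r-1}$ containing $0$. Each $\epsilon\in\Sigma$ defines a curve $V(t_1-\epsilon_1,\dots,t_{r-1}-\epsilon_{r-1})$ in $\Spec O_r$. Let $\A_\Sigma$ be the category of admissible $B_r$-modules supported on the union of these curves, and let $\A_0$ be the subcategory of those supported at the closed point.

By Lemma \ref{lem:chart}, the \emph{generic fibre} $X_\eta=X[1/t]$ of $X\in\A_\Sigma$ is a perfect $P_r$-complex with homology of finite length. It has one component for each $\epsilon\in\Sigma$. The corresponding completion of $P_r$ is that of the ring $Q$ above, with
\[
L=k((t)),\qquad z=(t_1-\epsilon_1,\dots,t_{r-1}-\epsilon_{r-1},Y_r).
\]
So we may regard $X_\eta$ as an object of a sum $\bigoplus_{\epsilon\in\Sigma}\D_\epsilon$ of copies of $\D$. We write $\pt_\epsilon$ for the object $\pt$ of $\D_\epsilon$, and apply $\sq$ componentwise.

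\begin{defi}
A \emph{family of amplitude $s$} is an object $X\in\A_\Sigma$ such that $X/t$ lies in $[0,s]$ and $[X]=0$ in $K_0(\A_\Sigma)$. We say that $(r,s)$ is \emph{attainable} if, for some $\Sigma$, each $\Pi_j(\pt_\epsilon)$ with $0\le j<s$ and $\epsilon\in\Sigma$ is the generic fibre of a family of amplitude $s$.
\end{defi}

\begin{lem}\label{lem:base}
The pair $(1,s)$ is attainable for some $s\ge1$.
\end{lem}

\begin{proof}
Here $P_1=R((t))$. Consider the complexes $E$ for which $E\otimes k((t))$ is the generic fibre of an admissible $B_1$-module without negative homology. This class contains $A$, and it is closed under extensions by \ref{A1}. By Lemma \ref{lem:summand}, there is such a module with $R((t))$ as a summand of its generic fibre. Lift a multiple of the complementary projection, and let $X$ be its cone. Then $[X]=0$ and $X_\eta\cong\Pi_0(\pt)$.

Over $R[[t]]$, the module $X$ is quasi-isomorphic to a finite free complex in degrees $0,\dots,u$, with $u\ge1$. The same holds for the admissible module $X^\vee=\mathbf R\Hom_{R[[t]]}(X,R[[t]])[u]$, which has class zero and generic fibre $\Pi_{u-1}(\pt)$. The shifts $X[j]$ and $X^\vee[j]$ with $0\le j\le u$ show that $(1,2u)$ is attainable.
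\end{proof}

\begin{cons}\label{cons}
Let $X\in\A_\Sigma$ with $X_\eta\cong U\oplus V$, and let $\beta_0\colon V[-1]\to U$ be a map. Lift a multiple of the projection onto $V$ to an endomorphism of $X$. Its cone $X''$ has generic fibre $U\oplus U[1]$. Lifting a multiple of $U\oplus U[1]\to U\to X_\eta$ gives a triangle
\[
X'\xrightarrow{\ \gamma\ }X''\longrightarrow X
\]
in $\A_\Sigma$, with $X'_\eta\cong V[-1]\oplus U[1]$ and $\gamma_\eta=0\oplus\id$. For any large $q$, there is a map $\beta\colon X'\to X''$ with $\beta_\eta=t^q\beta_0\oplus0$. The object $\widetilde X=\cone(\gamma+t\beta)$ satisfies
\[
\widetilde X/t\cong X/t,\qquad[\widetilde X]=[X]\ \text{ in }K_0(\A_\Sigma),\qquad\widetilde X_\eta\cong\cone(\beta_0).
\]
\end{cons}

\begin{lem}\label{lem:move}
If $X\in\A_\Sigma$ and $X_\eta\sq E$, there is $\widetilde X\in\A_\Sigma$ with generic fibre $E$, having the same class and the same reduction modulo $t$ as $X$. If $\alpha\colon X\to X_+$ is generically invertible, we can choose $\widetilde X$ and $\widetilde X_+$ together with a map $\widetilde X\to\widetilde X_+$ whose cone is $\cone(\alpha)$.
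\end{lem}

\begin{proof}
For the first claim, apply Construction \ref{cons} repeatedly. For the second, use the same $X''$ for both objects at each step, by means of $X''\to X\to X_+$. The octahedral axiom gives a map $\iota\colon X'\to X'_+$ with cone $\cone(\alpha)[-1]$ and with $\gamma=\gamma_+\iota$. Choose $\beta_+$ first and put $\beta=\beta_+\iota$. Then apply the octahedral axiom to $\gamma+t\beta=(\gamma_++t\beta_+)\iota$.
\end{proof}

To use Lemma \ref{lem:cancel} we need to control classes in $K_0$. Let $\A$ be a triangulated category of admissible modules or of perfect complexes, and let $h$ be an element of the base ring. If $\A_h$ denotes the subcategory of objects with $X[1/h]=0$, then $\A/\A_h=\A[1/h]$, and there is a localization sequence
\begin{equation}\label{eq:loc}
K_1(\A[1/h])\xrightarrow{\ \partial\ }K_0(\A_h)\longrightarrow K_0(\A).
\end{equation}
The first group is unchanged by idempotent completion, see \cite[1.8.2, 1.10.1]{TT90}. If $\alpha,\alpha'\colon X'\to X''$ become invertible in $\A[1/h]$, the usual description of the boundary map gives
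\begin{equation}\label{eq:boundary}
[\cone\alpha']-[\cone\alpha]=\partial[\alpha^{-1}\alpha'].
\end{equation}

\begin{lem}\label{lem:classes}
Suppose that $\Sigma$ shows $(r,s)$ to be attainable, with $s\ge2$. Then every element of the kernel $\N$ of $K_0(\A_0)\to K_0(\A_\Sigma)$ is the class of a family of amplitude $s$ with zero generic fibre.
\end{lem}

\begin{proof}
The classes of such families form a submonoid $\mathcal M$ of $\N$. For $\epsilon\in\Sigma$, choose families $X_0$ and $X_1$ of amplitude $s$ with generic fibres $\Pi_0(\pt_\epsilon)$ and $\Pi_1(\pt_\epsilon)$, and a generically invertible map $\alpha\colon X_0[1]\to X_1$. Put $\kappa_\epsilon=[\cone\alpha]\in\N$, and let $\N_0$ be the subgroup generated by these finitely many classes.

Let $\theta$ be an automorphism of a flat module $C\in\D_\epsilon$, and choose $b$ with $\Pi_1(\pt_\epsilon)^{\oplus b}\sq\Pi_1(C)$. Apply Lemma \ref{lem:move} to $\alpha^{\oplus b}$ along
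\[
\Pi_1(\pt_\epsilon)^{\oplus b}\sq\Pi_1(C)\sq0,
\]
with $\beta_0=\id$ in the last step. We obtain families $J_0,J_1\in\A_0$ with $[J_0]+[J_1]=b\kappa_\epsilon$. Given $e\in\mathbb Z$, take the exponent $q$ in the last step so large that it also serves for $\beta_0=\theta^e$. By \eqref{eq:boundary}, using $\theta^e$ in the construction of $J_1$ changes $[J_1]$ by $-e\,\partial[\theta]$. Hence
\[
b\kappa_\epsilon+\mathbb Z\,\partial[\theta]\subseteq\mathcal M .
\]

The category $\A_\Sigma[1/t]$ contains all $\Pi_0(\pt_\epsilon)$, so its idempotent completion is $\bigoplus_\epsilon\D_\epsilon$. By \eqref{eq:loc} and Lemma \ref{lem:K1}, every $\lambda\in\N$ is a sum of classes $\partial[\theta]$. So there is $\kappa\in\N_0$ with $\kappa+\mathbb Z\lambda\subseteq\mathcal M$. Adding these inclusions for the elements $\lambda=\kappa_\epsilon$ shows that $\N_0\subseteq\mathcal M$. For arbitrary $\lambda$ we then have $\lambda=(\kappa+\lambda)+(-\kappa)\in\mathcal M$.
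\end{proof}

\subsection{Lowering the amplitude}
In the inductive step we deform a complex into many points and one remainder, which does not depend on the number of points. We then superimpose translates, so that each remainder is cancelled by points of the other translates.

\begin{prop}\label{prop:step}
If $s\ge1$ and $(r,s+1)$ is attainable, then so is $(r+1,s)$.
\end{prop}

\begin{proof}
Write $t=t_r$ and $\tau=t_{r+1}$, and define $\Pi$ as in Lemma \ref{lem:cancel}. Let $z=(z_1,\dots,z_m)$ be the list of $t_1,\dots,t_r$ and the variables of degree zero of $B_r$. The latter form the set $Y_{r+1}$ of $B_{r+1}$.

\emph{The remainder.} Put $U=\Pi(\pt_0)^{\oplus c^m}$. By hypothesis, there is a family $X$ of amplitude $s+1$ with $X_\eta\cong U\oplus U[1]$. Apply Construction \ref{cons} with $\beta_0=\id$. The object $J_1=\cone(\gamma+t\beta)$ belongs to $\A_0$ and has class in $\N$. By Lemma \ref{lem:classes}, after adding a family with zero generic fibre to both $X$ and $X''$, we may assume that $[J_1]=0$ in $K_0(\A_0)$.

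For a field $L\supseteq k$ and a unit $u\in L[[t]]$, let $J_u$ be the cone of $\gamma+tu\beta$ after extending scalars from $k[[t]]$ to $L[[t]]$. It is an object of the category $\D$ attached to $R_L[z]$, and it lies in $[0,s]$ by \ref{A3}. A scalar automorphism of $U$ has class zero in $K_1$, because $U$ has the form $E\oplus E[1]$. So \eqref{eq:boundary} gives $[J_u]=[J_1\otimes L]=0$ in $K_0(\D)$.

Lift a multiple of the projection of $X'_\eta$ onto its first summand. By \ref{A1} we get an endomorphism $\pi$ of $X'$ with $\gamma\pi=0$ and $\beta\pi=t^{\nu-1}\beta$, for some $\nu\geq1$. For $v\in L[[t]]$ the map $1+tv\pi$ is invertible by Nakayama's lemma, and
\[
(\gamma+tu\beta)(1+tv\pi)=\gamma+tu(1+t^\nu v)\beta .
\]
So $J_u$ depends only on $u$ modulo $t^\nu$. Apply Lemma \ref{lem:cancel} to the unit $\sum_{l<\nu}u_lt^l$ over the rational function field $k(u_0,\dots,u_{\nu-1})$, and then extend scalars. We obtain a single integer $b\ge\nu$ such that
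\begin{equation}\label{eq:uniform}
J_u\oplus\Pi(\pt)^{\oplus(b-1)}\sq0
\end{equation}
for every $L$ and every $u$ whose first $\nu$ coefficients are algebraically independent over $k$.

\emph{The deformation.} Let $f=\prod_{l=1}^b(t-\rho_l)$, where the $\rho_l\in\tau k[[\tau]]$ are algebraically independent over $k$. Pull $X'$ and $X''$ back along $O_r\subset O_{r+1}$, and let $X(f)$ be the cone of $\gamma+tf\beta$. This is an admissible $B_{r+1}$-module supported on $V(t_1,\dots,t_{r-1},tf)$. Its reduction modulo $\tau$ is $\cone(\gamma+t^{b+1}\beta)$, which lies in $[0,s]$ by \ref{A3}.

Apply \eqref{eq:boundary} with $h=tf$ to the admissible modules supported on $V(t_1,\dots,t_{r-1})$. As before, it shows that $X(f)$ has the same class as the pullback of $J_1$ among the modules supported on $V(t_1,\dots,t_{r-1},tf)$. This class is zero. So $X(f)$ is a family of amplitude $s$.

Now invert $\tau$, so that $L=k((\tau))$. The component of $X(f)$ at $t=0$ is $J_f$, to which \eqref{eq:uniform} applies. Away from $t=0$, the module $X(f)$ is the cone of $f$ on the pullback of $U$. Hence its component at $t=\rho_l$ is $\Pi(Z_l)^{\oplus c^m}$ for some point $Z_l$.

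\emph{The translates.} The field $k((\tau))$ has infinite transcendence degree over $k$. Put $\epsilon_0=0$ and choose algebraically independent $\epsilon_1,\dots,\epsilon_b\in\tau k[[\tau]]$. Let $f_i=\prod_{l\ne i}(t+\epsilon_i-\epsilon_l)$, and let $\psi_i$ be the automorphism $t\mapsto t-(\epsilon_i/\tau)\tau$ of $O_{r+1}$ that fixes the other variables. The associated map \eqref{eq:pull} fixes $Y_{r+1}$, so $\psi_i^*$ simply translates generic fibres. Therefore
\[
\bigoplus_{i=0}^b\psi_i^*X(f_i)
\]
is a family of amplitude $s$ for the set $\Sigma'=\{(0,\dots,0,\epsilon_i):0\le i\le b\}$. The component of its generic fibre at $\epsilon_i$ is the sum of $J_{f_i}$ and $b$ objects of the form $\Pi(Z)^{\oplus c^m}$. Calling this component $E_i$, Lemma \ref{lem:pairs} and \eqref{eq:uniform} give
\[
E_i\sq J_{f_i}\oplus\Pi(\pt)^{\oplus b}\sq\Pi(\pt).
\]
We have $\Pi(\pt)\sq0$, and also $\Pi(\pt)\sq\Pi_j(\pt)$ for $0\le j<s$. Lemma \ref{lem:move} now provides the required families.
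\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modules}]
By Lemma \ref{lem:base} and Proposition \ref{prop:step}, some pair $(r,1)$ is attainable. Let $X$ be a family of amplitude one with generic fibre $\Pi_0(\pt_0)$, and apply Construction \ref{cons} with $U=\pt_0$ and $\beta_0=\id$. With $t=t_r$ and $\tau=t_{r+1}$, pull back to $B_{r+1}$ and put $G=\cone(\gamma+t\tau\beta)$.

The complex $G/(t-\tau)=\cone(\gamma+t^2\beta)$ has homology of finite length, and it is discrete by \ref{A3}. By Nakayama's lemma, $G$ is discrete and $t-\tau$ is regular on it. Moreover $G[1/t]$ is the quotient by $\tau$ of the pullback of $\pt_0$. So $G$ is Cohen--Macaulay of dimension one, and it is killed by $(F,t_1,\dots,t_{r-1},t\tau)^{a_0}$ for some $a_0$.

Define $\psi\colon O_{r+1}\to O_n$ by fixing $t_1,\dots,t_{r-1}$ and sending $t\mapsto t_i$ and $\tau\mapsto t_r\cdots t_n/t_i$. The images form a regular sequence, so $\psi$ is flat. Put $G_i=\psi^*G$, taking the first $r$ rows of the matrix in \eqref{eq:pull} to be the evident unit vectors. The variables in $Y_i$ then act through the variables $g_I$ of degree zero with $I\subseteq\{1,\dots,r-1\}$, and these kill $\pt_0$. Hence $G_i[1/t_i]\cong P_i/(Y_i,x)$. The other properties are inherited from $G$.
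\end{proof}

\section{From modules to algebras}\label{sec:algebras}

We fix $r$ and $a_0$ as in Theorem \ref{thm:modules}, and prove the following.

\begin{thm}\label{thm:algebra}
For some $n$ there exist a module-finite local $R\otimes O_n$-algebra $S$ with residue field $k$, flat over $R$, and a map of dg $R$-algebras $A\to\Kos(t;S)$.
\end{thm}

Put $C_N=H_0(B_n)/\F^N$. We will construct a flat module that maps onto $C_N$ with kernel killed by $\F^N$. Such a module is a square-zero extension of $C_N$, and hence a ring. We first approximate $C_N$ by an admissible module (Proposition \ref{prop:approx}), and then remove its higher homology (Proposition \ref{prop:reduce}). It is essential that the constants in both steps are independent of $N$ and $n$.

\subsection{A uniform approximation}
Let $W$ be the free graded-commutative $R$-algebra on symbols $g$ and $dg$, for the variables $g$ of $A$, with the evident differential. The map $R\to W$ is a quasi-isomorphism. The kernel of the natural map $W\to A$ is generated by the even elements $g'=dg-d_Ag$, and $W$ is also free on the $g$ and $g'$. We filter $W$ by the powers $F^jW$ of this kernel, with $F^jW=W$ for $j\le0$.

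A \emph{weighted module} is a dg $W$-module with a basis in non-negative degrees, each basis element having an integer weight, such that the differential preserves the resulting filtration. A map \emph{loses at most $a$} if it carries $F^{j+a}$ into $F^j$ for all $j$. A $W$-linear map between weighted modules of finite rank has bounded loss.

\begin{lem}\label{lem:W}
There are integers $a,s\geq1$ and a weighted module $W'$, with non-negative weights and finitely many basis elements of each weight, such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item the complex $\gr W'$ lies in $[0,s]$;
\item there are $W$-linear chain maps $\iota\colon W\to W'$ and $p\colon W'\to W$ with $p\iota=\id$, and a $W$-linear homotopy $\iota p\simeq\id$, all losing at most $a$;
\item the map $H_j(W'/F^{l+a})\to H_j(W'/F^l)$ is zero for all $j\ge1$ and all $l$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a weighted module \emph{small} if it has finite rank and the homology of its associated graded complex is bounded. Let $\mathcal C$ be the class of $R$-complexes quasi-isomorphic to small modules. It is closed under $[1]$. It is also closed under extensions: an extension class is represented by a $W$-linear chain map, which becomes filtered once the weights of its source are lowered.

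The class $\mathcal C$ contains $A$. Indeed, $dg'$ lies in the ideal generated by the earlier elements $g'$. Suppose that the quotient of $W$ by this ideal has been resolved by a dg algebra $E$, through a map that is a surjective quasi-isomorphism on each $F^j$. Then $g'$ lifts to a cycle in $F^1E$. As $g'$ is a polynomial variable, adjoining an exterior variable of weight one to kill this cycle resolves the next quotient. We end with a small resolution of $A$.

By Lemma \ref{lem:summand} we get $R\oplus R[1]\in\mathcal C$. So there are a small module $\Gamma'$ and a $W$-linear quasi-isomorphism $W\oplus W[1]\to\Gamma'$. Its mapping cylinder $\Gamma$ is small if the four new basis elements receive the same sufficiently low weight. Forgetting the filtration, we have a decomposition of dg $W$-modules
\[
\Gamma=W\oplus W[1]\oplus\Gamma''
\]
with $\Gamma''$ contractible. Shift the weights of $\Gamma$ to make them non-negative.

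Let $\Gamma_e$ be a copy of $\Gamma$ with weights raised by $eq$, and put $W'=\bigoplus_{e\ge0}\Gamma_e$. We add to its differential the maps of degree $-1$ that identify $W[1]\subset\Gamma_e$ with $W\subset\Gamma_{e+1}$. For large $q$ these maps strictly raise the filtration. Then $\gr W'=\bigoplus_e\gr\Gamma_e$, which gives (i). The module $W'$ is the sum of $W\subset\Gamma_0$, copies of the cone of $\id_W$, and copies of $\Gamma''$. Using the same contraction for each $e$ gives (ii).

Next, grade $W$ by word length in the symbols $g$ and $dg$. The derivation $dg\mapsto g$, $g\mapsto0$, divided by the word length, is an $R$-linear contraction of $W$ onto $R$. It preserves the powers of $\mathfrak n=(g,dg)$. The ideals $\mathfrak n$ and $F^1W$ agree modulo the ideal generated by $\m$ and the $g$, whose $c$-th power is zero. So $F^{j+c}W\subseteq\mathfrak n^j$ and $\mathfrak n^{j+c}\subseteq F^jW$, and the contraction loses at most $2c$. Together with (ii), it gives a contraction $h$ of $W'$ onto $R$ with bounded loss, and we enlarge $a$ to bound this loss. If $w$ has positive degree and $dw\in F^{l+a}$, then $w=dhw+hdw$ with $hdw\in F^l$. This proves (iii).
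\end{proof}

For $r\le i\le n$, write $Z=(Y_i,x)$ and let $\z$ be the ideal that it generates in $P_i$. Since $x$ is a regular sequence, $O_n[1/t_i][Y_i]$ is flat over the polynomial ring $k[Z]$. We will also use the Auslander--Buchsbaum formula in the following form. If $H_\sigma(M)$ is the top homology of an admissible module $M$, and $\p\subset O_n$ is an associated prime of $H_\sigma(M)$, then
\begin{equation}\label{eq:AB}
\operatorname{ht}\p+\sigma=\pd M_\p\le\pd_{O_n}M .
\end{equation}

\begin{prop}\label{prop:approx}
Let $a$ and $s$ be as in Lemma \ref{lem:W}. For every $N\geq c$ and all sufficiently large $n$, there is an admissible $B_n$-module $M$ such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item $M$ lies in $[0,s]$, is supported on $V(x)$, and has $\pd_{O_n}M\le n$;
\item there is a surjection $H_0(M)\to C_N$ with kernel killed by $\F^{2a}$;
\item $H_j(M)[1/t_i]$ is killed by $\z^a$ for $j\ge1$ and $r\le i\le n$.
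\end{enumerate}
\end{prop}

\begin{proof}
The map $W\to B_n$ given by $g\mapsto g_\emptyset$ sends each $g'$ into $F$. Filter $X=W'\otimes_WB_n$ using the weights of $W'$ and the powers of $\F$, and put $M=X/F^{N+a}X$.

Each $\F^l/\F^{l+1}$ is a finite complex of finite free $R\otimes O_n/(x)$-modules, in degrees bounded independently of $n$. Only finitely many basis elements of $W'$ contribute to $M$. So $M$ is admissible and supported on $V(x)$, and $\pd_{O_n}M$ is bounded independently of $n$. We take $n>r$ larger than this bound.

The map $p$ induces a surjection $M\to B_n/\F^N$, and hence a surjection $H_0(M)\to C_N$. An element $w\in X$ of degree zero is homologous to $\iota p(w)$. If its class is in the kernel, it is therefore homologous to an element of $\iota(\F^N)\subseteq F^{N-a}X$. This proves (ii).

By Lemma \ref{lem:chart} we have $B_n[1/t_i]=W\otimes O_n[1/t_i][Y_i]\otimes\Lambda$, where $\Lambda$ is free over $k$ on the pairs $g_I,dg_I$ of that lemma with $I\neq\emptyset$. The ideal $\F$ is generated by the $g'$, by $Z$, and by the generators of $\Lambda$. The part of $\Lambda$ of any given positive word length is acyclic. Hence, as a complex of $P_i$-modules,
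\[
M[1/t_i]\simeq\Big(\bigoplus_{l\ge0}W'/F^{N+a-l}\otimes k[Z]_l\Big)\otimes_{k[Z]}O_n[1/t_i][Y_i].
\]
By Lemma \ref{lem:W}, this complex lies in $[0,s]$ and satisfies (iii). Finally, suppose that the top homology of $M$ is in a degree $\sigma>s$. By \eqref{eq:AB} it has a non-maximal associated prime. This prime contains $x$, so it omits some $t_i$ with $i\ge r$. That is a contradiction, and (i) follows.
\end{proof}

\subsection{Removing the higher homology}

\begin{defi}
A complex $E$ of $P_i$-modules is \emph{$e$-thin} if
\[
H_j(E\lo_{P_i}\z^{l+e})\longrightarrow H_j(E\lo_{P_i}\z^l)
\]
is zero for all $j\ge1$ and $l\ge0$. A dg $B_n$-module $M$ is \emph{$e$-thin} if $M[1/t_i]$ is $e$-thin for all $r\le i\le n$.
\end{defi}

\begin{lem}\label{lem:thin}
\begin{enumerate}[label=\upshape(\roman*)]
\item An extension of an $e$-thin complex by an $e'$-thin complex is $(e+e')$-thin.
\item If a module $H$ is killed by $\z^e$, then all shifts of $H$ are $e$-thin.
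\item The module $P_i/\z^q$ is $1$-thin for all $q\geq0$.
\item The module $M$ of Proposition \ref{prop:approx} is $a_1$-thin, where $a_1=(s+2)a+c+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the long exact sequences. For (ii) and (iii), flatness allows us to compute over $k[Z]$, where $(Z)^l$ has a linear resolution. Thus $\Tor_j(k,(Z)^l)$ is concentrated in internal degree $l+j$. For $j\ge1$, the module $\Tor_j(k[Z]/(Z)^q,(Z)^l)$ is concentrated in internal degree $l+j+q-1$. The maps induced by $(Z)^{l+1}\subset(Z)^l$ preserve internal degrees, so they vanish in both cases. This proves (iii) and the case $e=1$ of (ii). The general case follows from (i).

For (iv), Lemma \ref{lem:chart} gives $\z^N\subseteq\F^NP_i\subseteq\z^{N-c}$. So $C_N[1/t_i]$ is an extension of $P_i/\z^{N-c}$ by a module killed by $\z^c$. Now apply (i)--(iii) to the Postnikov tower of $M[1/t_i]$.
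\end{proof}

\begin{prop}\label{prop:reduce}
Let $M$ be an admissible $e$-thin $B_n$-module, supported on $V(x)$, with $\pd_{O_n}M\le n$. Suppose that $M$ lies in $[0,\sigma]$ with $\sigma\ge1$. Then there is a triangle of admissible modules
\[
G[\sigma-1]\longrightarrow M'\longrightarrow M,
\]
where $G$ is discrete and killed by $\F^{ea_0}$, and $M'$ lies in $[0,\sigma-1]$. The module $M'$ is $e(1+a_0)$-thin, is supported on $V(x)$, and has $\pd_{O_n}M'\le n$.
\end{prop}

\begin{proof}
Let $\p\subset O_n$ be an associated prime of $H_\sigma(M)$, of height $h$. By \eqref{eq:AB} we have $h\le n-\sigma$. So $\p$ contains $x$ and omits some $t_i$ with $i\geq r$. Put $P=(P_i)_\p=R\otimes(O_n)_\p[Y_i]$, and let $E$ be the injective hull of $P/(\m,\p,Y_i)$. Choose a sequence $y$ of length $h-r$ in $\p$ that is regular on $O_n/(x)$.

Thinness with $l=0$ says that $H_\sigma(M_\p)\to H_\sigma(M_\p\lo_PP/\z^e)$ is injective. We also have
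\[
\Hom_{D(P)}\big(M_\p,(0:_E\z^e)[\sigma]\big)=\Hom_P\big(H_\sigma(M_\p\lo_PP/\z^e),E\big).
\]
The $\p$-power torsion of $H_\sigma(M_\p)$ has finite length and is supported at $(\m,\p,Y_i)$. Hence there is a map $M_\p\to(0:_E\z^e)^{\oplus\rho}[\sigma]$ that is injective on this torsion. The complex $M_\p$ is perfect over $P$. So, after replacing the elements of $y$ by powers, the map factors through $T^{\oplus\rho}[\sigma]$, where $T=(0:_E(\z^e,y))$.

The module $T$ is the Matlis dual of $P/(\z^e,y)$. The latter has a filtration with $e$ layers, each finite free over the artinian Gorenstein ring $P/(\z,y)$. So $T$ has such a filtration too. By Theorem \ref{thm:modules}, the sequence $y$ is regular on $G_i$. Thus $G_i/yG_i$ is a discrete admissible module of projective dimension $h$ over $O_n$, and its localization at $\p$ is $P/(\z,y)$.

Lifting the extension classes by \ref{A1}, we obtain a discrete admissible module $G(\p)$ with localization $T^{\oplus\rho}$. It has $e$ layers, each a finite sum of copies of $G_i/yG_i$. So it is killed by $\F^{ea_0}$ and has projective dimension at most $n-\sigma$ over $O_n$. By \ref{A1} again, our map lifts up to a unit to a map $M\to G(\p)[\sigma]$.

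Let $G$ be the sum of the $G(\p)$ over the finitely many associated primes. The kernel of $H_\sigma(M)\to G$ has no associated prime, so it is zero. The fibre $M'$ of $M\to G[\sigma]$ therefore lies in $[0,\sigma-1]$. Its other properties follow from the triangle and Lemma \ref{lem:thin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
The integers $a$, $a_0$, $a_1$ and $s$ do not depend on $N$ or $n$. Put
\[
N=2a+a_1(1+a_0)^s,
\]
and choose $n$ and $M$ as in Proposition \ref{prop:approx}. Apply Proposition \ref{prop:reduce} for $\sigma=s,s-1,\dots,1$. We obtain a discrete admissible module $S$, which is flat over $R$ by \ref{A2}. Only the last step changes $H_0$. Hence $S\to H_0(M)$ is surjective, and its kernel is killed by $\F^{a_1(1+a_0)^s}$. Consequently the kernel $I$ of the surjection $S\to C_N$ is killed by $\F^N$.

Write $B=H_0(B_n)$, and choose $u\in S$ lifting $1\in C_N$. Consider the $B$-linear surjection from the trivial square-zero extension
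\[
B\ltimes I\longrightarrow S,\qquad(b,v)\longmapsto bu+v .
\]
Its kernel is $\{(b,-bu):b\in\F^N\}$, which is an ideal because $\F^NI=0$. So $S$ is a commutative $B$-algebra, with $I^2=0$ and $S/I=C_N$. The ring $C_N$ is local with residue field $k$, and hence so is $S$. It is finite over $O_n$ since it is admissible. Composing \eqref{eq:univ} with the map induced by $B_n\to B\to S$ gives $A\to\Kos(t;S)$.
\end{proof}

\section{The deviations of a flat extension}\label{sec:deviations}

For a dg algebra $D$ with a surjection onto $k$, put $\pi_j(D)=H_j(\mathbb L_{k/D})$, where $\mathbb L$ is the cotangent complex. Passing to the indecomposables of a semifree model gives a natural map $\Tor_j^D(k,k)\to\pi_j(D)$ for $j\geq1$. When $D$ is a local ring with residue field $k$ of characteristic zero, this map identifies $\pi_*(D)$ with the indecomposables of $\Tor^D_*(k,k)$, see \cite[\S7]{Qui70}. So the notation agrees with that of the introduction.

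\begin{thm}\label{thm:main}
Let $(R,\m,k)$ be an artinian local ring containing $\mathbb Q$, and let $N$ be an integer. There is a flat local homomorphism $R\to S$, where $S$ is complete and noetherian with residue field $k$, such that $\pi_j(R)\to\pi_j(S)$ is zero for every odd $j$ with $3\le j\le N$.
\end{thm}

\begin{proof}
Choose a coefficient field $k\subseteq R$. We first reduce to the graded Gorenstein case. Take $q\ge3$ with $\m^q=0$. Let $R'$ be the quotient of $\operatorname{Sym}_k(\m)$ by the ideal generated by $\operatorname{Sym}^q(\m)$ and the kernel of $\operatorname{Sym}^2(\m)\to\m^2$. It is a graded artinian ring that maps onto $R$.

Regard the entries of the minimal resolution of $k$ over $R$ as linear forms in $R'$. By the choice of the quadratic relations, they define a complex of free $R'$-modules augmented to $k$. Comparing this complex with a resolution of $k$ over $R'$ gives a section of $\Tor^{R'}(k,k)\to\Tor^R(k,k)$. Next, the ring $R''=R'\ltimes\Hom_k(R',k)$ is Gorenstein and retracts onto $R'$. It is graded with $R''_0=k$ once the second summand is shifted into positive degrees. So $\pi_*(R'')\to\pi_*(R)$ is surjective. If $R''\to S''$ satisfies the theorem, then so does $R\to R\otimes_{R''}S''$. We may thus assume that $R$ is graded and Gorenstein.

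Start from the Koszul complex on generators of $\m$. For $j=2,4,\dots$ up to $N$, in turn, adjoin finitely many exterior variables of degree $j+1$ to kill the homology in degree $j$. We obtain a dg algebra $A$ as in Section \ref{sec:universal}, with $H_0(A)=k$ and $H_j(A)=0$ for even $j$ with $0<j\le N$. The spectral sequence of the bar construction converges to $\Tor^A(k,k)$, and its first page is the sum of the tensor powers of $H_{>0}(A)[1]$. Hence $\Tor^A_j(k,k)=0$ for odd $j\le N$.

Let $S$ be given by Theorem \ref{thm:algebra}, and put $D=\Kos(t;S)$. The map $R\to D$ factors through $A$, and $\Tor^R_j(k,k)\to\pi_j(R)$ is surjective. So $\pi_j(R)\to\pi_j(D)$ is zero for odd $j\le N$. On the other hand $\mathbb L_{D/S}\lo_Dk\cong k^n[1]$, and the transitivity triangle for $S\to D\to k$ shows that $\pi_j(S)\to\pi_j(D)$ is injective for $j\ge2$. The theorem follows.
\end{proof}

\begin{cor}\label{cor:andre}
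Let $R$ be an artinian local ring containing $\mathbb Q$. For every $q\geq2$ there is a flat local homomorphism $R\to S$ of noetherian rings with $\delta_i=\varepsilon_{2i-1}(R)$ for $2\le i\le q$. In particular, the following are equivalent:
\begin{enumerate}[label=\upshape(\roman*)]
\item $R$ is a complete intersection;
\item $\varepsilon_j(S)=\varepsilon_j(R)+\varepsilon_j(\overline S)$ for all $j\ge3$ and all flat local homomorphisms $R\to S$ of noetherian rings;
\item the same equality holds for $j=3$.
\end{enumerate}
\end{cor}

\begin{proof}
The integer $\delta_i$ is the dimension of the kernel of $\pi_{2i-1}(R)\to\pi_{2i-1}(S)$, so the first claim is Theorem \ref{thm:main}. The exact sequences and \eqref{eq:add} hold for any flat local homomorphism, after extending scalars to the residue field of $S$. If $R$ is a complete intersection, then $\pi_j(R)=0$ for $j\ge3$, which gives (ii), and (ii) implies (iii). If $R$ is not a complete intersection, then $\varepsilon_3(R)>0$ by \cite[7.3.3]{Avr98}, and the first claim contradicts (iii).
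\end{proof}

\end{document}
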